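\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cx}{\mathcal{C}}
\newcommand{\Ctot}{\mathcal{C}_{\mathit{tot}}}
\newcommand{\rKh}{\widetilde{\mathit{Kh}}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\gen}{\mathfrak{g}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ol}{\overline}
\newcommand{\Proj}{\mathcal{P}}

\begin{document}

\title[Concordance homomorphisms in Khovanov homology]{Concordance
homomorphisms from the perturbed geometric spectral sequence}
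\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K18, 57K10}

\begin{abstract}
Sarkar, Seed and Szab\'o combined Bar-Natan's perturbation of Khovanov
homology with Szab\'o's geometric spectral sequence, in search of
concordance invariants beyond Rasmussen's. We extract from their complex a
piecewise linear function $s_t(K)$ whose values are concordance
homomorphisms bounding the four-ball genus, and we compute it for an
infinite family of knots of unknotting number one. The homomorphisms span an
infinite-dimensional space. They split off a $\Z^\infty$ summand of the
concordance group, consisting of topologically slice knots whose Rasmussen
invariants vanish over every field.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Ras} Rasmussen used a perturbation of Khovanov homology \cite{Kho}
to define a concordance homomorphism $s$. Half of $s$ is a
\emph{slice-torus invariant} \cite{Liv,Lew}: a real-valued concordance
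homomorphism that bounds the four-ball genus from below, with equality for
positive torus knots. Many relatives followed, among them the invariants
$s^{\F}$ over other fields, the Steenrod refinements of Lipshitz--Sarkar
\cite{LS}, the quasi-additive functions of Lewark--Lobb \cite{LL}, the local
equivalence classes of Dunfield--Lipshitz--Sch\"utz \cite{DLS}, and Sano's
recent work on $y$-ified homology \cite{Sano}. Linear independence has been
established for various finite collections of homomorphisms of this kind
\cite{Lew,LZ,DLS}, and Lipshitz \cite{Lip} recently found at least six more
that are independent of $s$, of $\tau$, and of the invariants of \cite{DHST}.
In knot Floer homology, by contrast, the single function $\Upsilon$ of
Ozsv\'ath--Stipsicz--Szab\'o \cite{OSS} supplies infinitely many independent
homomorphisms. In \cite{SSS} Sarkar--Seed--Szab\'o built a complex over
$\F_2[H,W]$ containing both Bar-Natan's theory \cite{BN} and Szab\'o's
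spectral sequence \cite{Sz}, and attached $s$-invariants to certain regions
of the plane; annular versions appear in \cite{TZ}. They found no knot on
which these invariants differ from $s$.

In this paper we show that their complex knows much more about concordance
than $s$ does. The extra information is seen by regions that their
definition excludes. We recall the complex in Section~\ref{sec:background},
define the invariants in Section~\ref{sec:construction}, and prove
invariance in Section~\ref{sec:invariance}. Additivity and the other formal
properties are in Section~\ref{sec:properties}, and the main computation is
in Section~\ref{sec:independence}.

\subsection*{Construction} (Definition~\ref{def:st}) For a knot $K$, the
reduced complex of \cite{SSS} at $H=W=1$ has one-dimensional homology. Given
$t\geq0$, assign to each Khovanov generator the weight
$\gr_q-2(1-t)\gr_h$. We let $s_t(K)$ be the largest $m$ such that the
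homology is generated by a cycle all of whose terms have weight at least $m$.

\subsection*{Properties} Our results are the following.
\begin{itemize}[leftmargin=*]
\item (Propositions~\ref{prop:pl} and~\ref{prop:ends},
Corollary~\ref{cor:slice-torus}) For each $t\geq0$, $s_t/2$ is a slice-torus
invariant. The function $t\mapsto s_t(K)$ is continuous and piecewise
linear, and it equals $s^{\F_2}(K)$ for large $t$.
\item (Theorem~\ref{thm:main}) There are explicit knots $K_1,K_2,\dots$ of
unknotting number one, beginning with $10_{132}$, such that
\[
s_t(K_k)=\max\{-2,-2kt\}.
\]
\item (Corollary~\ref{cor:summand}) The homomorphisms
$s_{1/2},s_{1/3},\dots$ are linearly independent modulo all the Rasmussen
invariants, even on topologically slice knots. The jumps in the slope of
$s_t$ define a surjection from the concordance group onto $\Z^\infty$. It
vanishes on all quasipositive knots and all alternating knots, and it
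remains surjective on topologically slice knots.
\item (Corollary~\ref{cor:pages}) Szab\'o's spectral sequence has nonzero
differentials on arbitrarily late pages.
\end{itemize}
The proofs are combinatorial. They use one machine computation from the
literature, namely that the reduced Szab\'o homology of the torus knot
$T_{3,5}$ has rank one \cite{Seed}.

\subsection*{Motivation} The regions used in \cite{SSS} are closed under
increasing $\gr_h$ and $\gr_q$ separately, so that they span subcomplexes.
Our half-planes have this property only when $t\geq1$. However, a
concordance invariant does not need a subcomplex. It needs a region that is
preserved by the cobordism maps, and these can only move a generator by
non-negative combinations of $(0,2)$ and $(1,2)$ in the
$(\gr_h,\gr_q)$-plane. This allows the range $0\leq t<1$, and all the new
phenomena that we find occur there. We make no claim about the original
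invariants of \cite{SSS}.

The definition is modeled on $\Upsilon$. It amounts to giving $H$ and $W$
the valuations $1$ and $t$, a device that Kronheimer--Mrowka use in
instanton homology \cite{KM}. Since Szab\'o's theory was designed to imitate
the Floer homology of branched double covers, one may view $s_0$ as an
analogue of the equivariant invariants of Hendricks--Lipshitz--Sarkar
\cite{HLS} and Iida--Taniguchi \cite{IT}. The same analogy suggested the
examples, which are branch sets of half-integer surgeries on connected sums
of trefoils. The Khovanov homology of such branch sets was studied under
twisting by Watson \cite{Wat} and through immersed curves in \cite{KWZ,LZ}.
Stacking tangles to obtain inequalities goes back to work on Whitehead
doubles, such as \cite{Park}.

\section{Background}\label{sec:background}

We work over $\F_2$ unless another field is named. Links are oriented and
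carry a basepoint $p$. Diagrams are \emph{decorated}, meaning that the
surgery arc at each crossing is oriented. We need the following facts.

\begin{enumerate}[label=(X-\arabic*),ref=(X-\arabic*),leftmargin=*]
\item A Khovanov generator is a complete resolution in which some circles
are \emph{marked}. We write it as the monomial in the marked circles. Let
$\Cx$ be the quotient of the Khovanov chain group by the generators in which
the circle through $p$ is marked; this is the plus version of \cite{SSS}. If
the diagram has $n_+$ positive and $n_-$ negative crossings, a generator
with $u$ one-resolutions has
\[
\gr_h=u-n_-,\qquad
\gr_q=n_+-2n_-+u+\#\{\text{unmarked}\}-\#\{\text{marked}\}-1.
\]
Put $\gr_\delta=\gr_q-2\gr_h$, which is $-2$ times the delta grading of
\cite{SSS}. From now on, \emph{bidegree} means $(\gr_h,\gr_\delta)$.

\item There are endomorphisms $\dd_i$ and $\hh_i$ of bidegrees $(i,-2)$ and
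$(i,0)$, for $i\geq1$. They are defined on the whole chain group and descend
to $\Cx$. Their sums $\dd$ and $\hh$ commute and square to zero
\cite[Proposition~3.4]{SSS}. The reduced complex of Sarkar--Seed--Szab\'o is
\[
\Ctot=\Big(\Cx\otimes\F_2[H,W],\ \sum_i W^{i-1}(\dd_i+H\hh_i)\Big),
\]
where $H$ and $W$ have bidegrees $(0,-2)$ and $(-1,0)$. We write
$\partial=\dd+\hh$ and $\partial_1=\dd_1+\hh_1$. The homology of $\dd_1$ is
the reduced Khovanov homology $\rKh$, that of $\dd$ is the reduced Szab\'o
homology, and $\partial_1$ is the filtered Bar-Natan differential.

\item\label{x:d} A coefficient of $\dd$ is determined by a configuration of
circles and oriented arcs. Circles meeting no arc keep their markings and
are otherwise ignored. The remaining part matters only up to isotopy in
$S^2$, and it contributes when it belongs to one of five families
\cite[Definition~2.6]{SSS}. These configurations and their duals are
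connected, and they have the following features.
\begin{itemize}[leftmargin=*]
\item In Type A there are two starting circles, both unmarked, and every arc
joins one to the other.
\item In Types B and D all starting circles are marked, and the arcs contain
a directed cycle, possibly of length one.
\item In Type C there is one starting circle, with arcs on both sides of it.
Each inside arc is linked with each outside arc.
\item In Type E exactly one starting circle is unmarked. Every other
starting circle meets a single arc, which joins it to the unmarked one.
Every unmarked ending circle meets a single dual arc. When no arc joins a
circle to itself, such a configuration contributes precisely if its one
ending circle is marked and the arcs all point towards, or all point away
from, the unmarked starting circle.
\end{itemize}

\item\label{x:h} For a crossing $c$, let $\hh_c$ be the part of $\hh_1$ that
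changes the resolution at $c$. It merges two marked circles into a marked
circle, splits an unmarked circle into two unmarked circles, and is zero
otherwise. The $\hh_c$ commute and square to zero. For a set $S$ of
crossings put
\[
\theta_S=\prod_{c\in S}(1+\hh_c).
\]
These are commuting involutions, and taking all crossings gives $1+\hh$.
Reversing the decoration on $S$ replaces $\dd$ by $\theta_S\dd\theta_S$
\cite[Lemmas~3.8 and~3.10]{SSS}.

\item\label{x:lee} A checkerboard coloring divides the circles of the
oriented resolution into black and white ones, and each crossing joins
circles of different colors. Choose the coloring in which the circle through
$p$ is white, and put
\[
\gen=\prod_{b\text{ black}}x_b\prod_{w\text{ white}}(1+x_w)\in\Cx.
\]
This is the image of the sum of the two canonical generators attached to the
given orientation and its reverse \cite[Section~5]{SSS}. The classes
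$[\gen]$, one for each orientation up to overall reversal, form a basis of
$H_*(\Cx,\partial_1)$. The given orientation has $\gr_h=0$; for a
two-component link, the other class has $\gr_h$ equal to twice the linking
number. For a knot, $s^{\F_2}$ is the largest $m$ such that $[\gen]$ has a
representative in $\gr_q\geq m$ \cite{LS,KWZ}.

\item\label{x:cob} An \emph{elementary move} is an isotopy in $S^2$, or a
Reidemeister move, birth, death or saddle away from $p$. A sequence of them
presenting an oriented cobordism $S$ gives a chain map on $\Ctot$ of
bidegree $(0,\chi(S))$. Isotopic pointed links are related by isotopies in
$S^2$ and Reidemeister moves, and these give homotopy equivalences
\cite[Proposition~4.2, Lemma~4.9, Definitions~5.1 and~5.2]{SSS}. (The maps
are defined there on the unreduced complex. They preserve the subcomplex in
which the circle through $p$ is marked, so they descend.) The complex of a
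diagram is, up to a shift, the cone of the saddle map between the two
resolutions of any crossing. At $W=0$ one obtains Bar-Natan's cobordism maps
\cite[Proposition~5.3]{SSS}. Hence, if every component of $S$ meets the
incoming link, the map at $H=1$, $W=0$ sends $[\gen]$ to $[\gen]$
\cite[(BN-2)]{SSS}.

\item\label{x:T35} The group $\rKh(T_{3,5})$ has rank seven, with generators
in bidegrees
\[
(0,8),\ (2,8),\ (3,8),\ (5,8)\quad\text{and}\quad(4,6),\ (6,6),\ (7,6);
\]
see for example \cite{Bal}. The reduced Szab\'o homology of $T_{3,5}$ has
rank one. This is among the computations of Seed \cite{Seed}, who also
proves that the subcomplex and quotient versions of the reduced theory
agree.
\end{enumerate}

\begin{definition}
A linear map of bigraded vector spaces is \emph{admissible of degree $m$} if
it is a sum of homogeneous maps of bidegrees $(i,j)$ with $i\geq0$ and
$j\geq m$.
\end{definition}

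An $\F_2[H,W]$-linear map of bidegree $(0,m)$ between free modules becomes
admissible of degree $m$ at $H=W=1$. The part of the resulting map that
preserves $\gr_h$ is the specialization at $H=1$, $W=0$. The involutions
$\theta_S$ are admissible of degree zero.

\begin{definition}
A \emph{model} for a link is a finitely generated free bigraded complex over
$\F_2[H,W]$, together with a homotopy equivalence to $\Ctot$. It is
\emph{minimal} if its differential vanishes modulo $(H,W)$.
\end{definition}

Repeatedly canceling the entries of the differential that equal $1$ produces
a minimal model, whose generators form a basis of $\rKh$. We denote a model
by the span $M$ of its generators. We write $\partial$, $\partial_1$ and
$\dd$ for its differential at $(H,W)=(1,1)$, $(1,0)$ and $(0,1)$. Then
$\partial$ is a sum of homogeneous maps of bidegrees $(i,j)$ with $i\geq1$
and $j\geq-2$. The part with $i=1$ is $\partial_1$, the part with $j=-2$ is
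$\dd$, and minimality says that there is no part of bidegree $(1,-2)$. The
equivalence transports $[\gen]$ to $H_*(M,\partial_1)$.

\section{Construction}\label{sec:construction}

\begin{definition}
Fix $t\geq0$. The \emph{weight} of a homogeneous element is
\[
\wt_t=\gr_\delta+2t\,\gr_h.
\]
The weight of any other element is the least weight of its nonzero
homogeneous components. A $\partial$-cycle is a \emph{Lee cycle} if it is
homologous to a cycle supported in $\gr_h\geq0$ whose $\gr_h=0$ part
represents $[\gen]\in H_*(\Cx,\partial_1)$. The same definitions apply in
any model.
\end{definition}

An admissible map of degree $m$ raises weights by at least $m$, for every
$t\geq0$. The differential $\partial$ can lower weights when $t<1$, but this
will not matter.

\begin{proposition}\label{prop:cycle}
Every diagram has a Lee cycle $z$ with
\[
\wt_t(z)\geq n_+-n_--r+1\qquad\text{for all }t\geq0,
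\]
where $r$ is the number of circles in the oriented resolution.
\end{proposition}

We prove this at the end of the section. Filter $(\Cx,\partial)$ by $\gr_h$.
The resulting spectral sequence has $E^2=H_*(\Cx,\partial_1)$. Applied to
each orientation in turn, the proposition shows that all of $E^2$ consists
of permanent cycles. So the spectral sequence collapses, and a Lee cycle is
never a boundary. For a knot, $H_*(\Cx,\partial)$ is one-dimensional, and
the Lee cycles are exactly the cycles that are not boundaries.

\begin{definition}\label{def:st}
For $t\geq0$, let $s_t$ be the maximum of $\wt_t(z)$ over all Lee cycles
$z$.
\end{definition}

To write down a Lee cycle, we work in the unreduced chain group, starting
from the oriented resolution. The arcs that remain to be surgered are those
at the positive crossings, and each has one black end and one white end. For
a white circle $w$, let $\theta_w=\theta_S$, where $S$ is the set of
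positive crossings at $w$. For a set $U$ of white circles, let $m_U$ be the
generator in which exactly the circles of $U$ are unmarked.

\begin{lemma}\label{lem:star}
Suppose that at each white circle the arcs either all point in or all point
out. Then
\[
\dd\,m_U=\sum_{w\in U}(\theta_w+1)\,m_{U\setminus w},
\qquad\text{and}\qquad
(\theta_w+1)\,m_U=0\quad\text{for }w\in U.
\]
\end{lemma}

\begin{proof}
The second equation holds because $\hh_c$ vanishes on a merge involving an
unmarked circle. For the first, we go through the list in \ref{x:d}. No arc
joins a circle to itself, which excludes Type C. No arc joins two unmarked
circles, which excludes Type A. Every white circle is a source or a sink, so
there are no directed cycles, which excludes Types B and D.

A Type E configuration consists of a circle $w\in U$ and a non-empty set $S$
of arcs joining $w$ to distinct black circles. Each such configuration
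contributes, and its contribution is
$\big(\prod_{c\in S}\hh_c\big)m_{U\setminus w}$. If instead two arcs of $S$
go to the same black circle, this product is zero, since one of its factors
has to split a marked circle. Summing over $S$ gives
$(\theta_w+1)m_{U\setminus w}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cycle}]
By \ref{x:h}, the complexes of two decorations are isomorphic via some
$\theta_S$. This map is admissible of degree zero and its $\gr_h$-preserving
part is the identity. So we may choose the decoration, and we let all arcs
point towards their white ends.

Let $\theta$ be any product of the involutions $\theta_w$. The operator
$\theta\dd\theta$ comes from reversing all the arcs at certain white
circles. By Lemma~\ref{lem:star} it agrees with $\dd$ on each $m_U$. Since
$\theta$ commutes with $\hh$, we obtain
$\partial(\theta m_U)=\theta\,\partial m_U$.

Order the white circles, and put
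\[
\Theta=\prod_w\theta_w,\qquad
\theta_{>w}=\prod_{w'>w}\theta_{w'},\qquad
\Theta_U=\prod_{w\in U}\theta_{>w},\qquad
z=\sum_U\Theta_U\,m_U.
\]
We have $\hh\,m_U=(\Theta+1)m_U$, and
$\Theta_{U\cup w}=\Theta_U\theta_{>w}$ for $w\notin U$. Therefore
\[
\partial z=\sum_U\Theta_U\Big(\Theta+1+\sum_{w\notin U}
\theta_{>w}(\theta_w+1)\Big)m_U.
\]
By the second equation of Lemma~\ref{lem:star}, we may extend the inner sum
to all white circles. It then telescopes to $\Theta+1$, so $\partial z=0$.

The cycle $z$ is supported in $\gr_h\geq0$, and its $\gr_h=0$ part
$\sum_Um_U$ maps to $\gen$. So its image in $\Cx$ is a Lee cycle. Only the
sets $U$ containing the circle through $p$ contribute to the image. For
these, $m_U$ has $\gr_h=0$ and $\gr_q\geq n_+-n_--r+1$, and $\Theta_U$ does
not lower weights.
\end{proof}

\section{Invariance}\label{sec:invariance}

\begin{proposition}\label{prop:cobordism}
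Let $S$ be an oriented cobordism from $L$ to $L'$, presented by elementary
moves, such that every component of $S$ meets $L$. Then its map takes Lee
cycles to Lee cycles, and
\[
s_t(L')\geq s_t(L)+\chi(S).
\]
In particular, $s_t$ is an invariant of pointed links. It can be computed in
any model.
\end{proposition}

\begin{proof}
Let $f$ be the map of \ref{x:cob} at $H=W=1$. It is admissible of degree
$\chi(S)$, and its $\gr_h$-preserving part $f_0$ sends $[\gen]$ to $[\gen]$.
If a cycle $z$ is supported in $\gr_h\geq0$ and has $\gr_h=0$ part $z_0$,
then $f(z)$ is supported in $\gr_h\geq0$ and has $\gr_h=0$ part $f_0(z_0)$.
Thus $f$ takes Lee cycles to Lee cycles, raising their weights by at least
$\chi(S)$. The last two statements follow by applying this argument to a
homotopy equivalence and to its inverse.
\end{proof}

\begin{corollary}\label{cor:genus}
If two knots $K$ and $K'$ are joined by a connected oriented cobordism of
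genus $g$ in $S^3\times[0,1]$, then $|s_t(K)-s_t(K')|\leq2g$.
\end{corollary}

\begin{proof}
Choose an arc on the cobordism from one basepoint to the other, and
straighten it by an isotopy. The cobordism can then be presented by
elementary moves. Apply Proposition~\ref{prop:cobordism} in both directions.
\end{proof}

\section{Properties}\label{sec:properties}

\begin{proposition}\label{prop:pl}
For a knot $K$, the function $t\mapsto s_t(K)$ is continuous and has
finitely many linear pieces. Each piece has the form $j+2it$, where
$\rKh(K)$ is nonzero in bidegree $(i,j)$.
\end{proposition}

\begin{proof}
In a minimal model, $s_t(K)$ is a maximum over finitely many cycles of a
minimum of such linear functions.
\end{proof}

Upper bounds on $s_t$ come from cocycles.

\begin{lemma}\label{lem:cocycle}
For a knot $K$ and $t\geq0$, there is a linear map $\phi\colon\Cx\to\F_2$
such that $\phi\partial=0$, $\phi(z)=1$ for every Lee cycle $z$, and $\phi$
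vanishes on all generators of weight greater than $s_t(K)$.
\end{lemma}

\begin{proof}
Let $Z$ be the space of cycles, and let $V$ be the span of the generators of
weight greater than $s_t(K)$. The projection $Z\to H_*(\Cx,\partial)=\F_2$
vanishes on $Z\cap V$. Extend it by zero to $Z+V$, and then arbitrarily to
$\Cx$.
\end{proof}

We turn to connected sums. The complex of a sum is a twisted tensor product,
but the twist can be moved to a place where it does no harm.

\begin{proposition}\label{prop:sum}
For the connected sum of two links at their basepoints,
$s_t(L\#L')\geq s_t(L)+s_t(L')$. Equality holds for knots.
\end{proposition}

\begin{proof}
Form the connected sum of diagrams $D$ and $D'$, with $p$ on the neck. In
every resolution, the circle through $p$ is the only one that meets both
halves. Thus $\Cx(D\#D')=\Cx(D)\otimes\Cx(D')$ as bigraded spaces, and the
element $\gen$ of the sum is $\gen\otimes\gen$.

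We claim that no configuration with arcs in both halves contributes to
$\dd$. If one did, then by connectedness the starting circle through $p$
would meet arcs in both halves, and the ending circle through $p$ would meet
dual arcs in both halves. Both circles are unmarked, so the configuration is
not of Type B, D or E. It is not of Type A, because the second starting
circle would also meet both halves. It is not of Type C, because arcs in
different halves are not linked. This proves the claim, so the operator
$\dd$ of the sum is $\dd\otimes1+1\otimes\dd$.

Each $\hh_c$ acts on one tensor factor. Hence, writing $\theta=1+\hh$, the
operator $1+\hh$ of the sum is $\theta\otimes\theta$ by \ref{x:h}. The
differential of the sum is therefore
\[
\partial^{\#}=\dd\otimes1+\hh\otimes\theta+1\otimes\partial.
\]
For homogeneous $x$, let $\epsilon(x)=\lfloor\gr_\delta(x)/2\rfloor$, and
define
\[
\Psi(x\otimes y)=x\otimes\theta^{\epsilon(x)}y.
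\]
This is an admissible involution of degree zero, so it preserves weights.
Its $\gr_h$-preserving part is the identity. The map $\dd$ changes the
parity of $\epsilon$, the map $\hh$ preserves it, and $\theta$ commutes with
$\partial$. Consequently
\[
\partial':=\Psi\partial^{\#}\Psi=\partial\otimes\theta+1\otimes\partial,
\]
and we may compute $s_t(L\#L')$ using $\partial'$.

If $z$ and $z'$ are cycles, then $z\otimes z'$ is a $\partial'$-cycle. Its
class depends only on $[z]$ and $[z']$, because
\[
\partial a\otimes z'=\partial'(a\otimes\theta z')
\qquad\text{and}\qquad
z\otimes\partial a'=\partial'(z\otimes a').
\]
So a tensor product of Lee cycles is a Lee cycle, and the inequality
follows.

For knots, take $\phi$ and $\phi'$ from Lemma~\ref{lem:cocycle}. Then
$(\phi\otimes\phi')\partial'=0$, and $\phi\otimes\phi'$ takes the value $1$
on $z\otimes z'$, hence on every Lee cycle. It vanishes on all generators of
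weight greater than $s_t(L)+s_t(L')$. This gives the reverse inequality.
\end{proof}

\begin{corollary}\label{cor:slice-torus}
For every $t\geq0$, $s_t/2$ is a slice-torus invariant.
\end{corollary}

\begin{proof}
The unknot has $s_t=0$. By Corollary~\ref{cor:genus} and
Proposition~\ref{prop:sum}, $s_t$ is a concordance homomorphism with
$|s_t|\leq2g_4$. Proposition~\ref{prop:cycle}, applied to the usual diagram
of a positive torus knot, gives
$s_t(T_{a,b})\geq(a-1)(b-1)=2g(T_{a,b})$.
\end{proof}

We will use three properties shared by all slice-torus invariants. Changing
a negative crossing to a positive one raises the invariant by an amount
between $0$ and $1$. On a strongly quasipositive knot the invariant equals
the genus \cite{Liv,Lew}. Finally, all slice-torus invariants agree on
\emph{squeezed} knots, a class that contains the quasipositive knots and the
alternating knots \cite{FLL}.

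\begin{proposition}\label{prop:ends}
Let $K$ be a knot. Then $s_t(K)=s^{\F_2}(K)$ for all sufficiently large $t$.
The reduced Szab\'o homology of $K$ is nonzero in $\gr_\delta=s_0(K)$.
\end{proposition}

\begin{proof}
Let $z$ be a Lee cycle of weight $s_t(K)$, and let $\phi$ be as in
Lemma~\ref{lem:cocycle}.

Since $s_t(K)$ is bounded, its last linear piece is a constant $m$. For
large $t$, it follows that $z$ is supported in $\gr_h\geq0$ and $\phi$ in
$\gr_h\leq0$. Their $\gr_h=0$ parts $z_0$ and $\phi_0$ are a cycle and a
cocycle for $\partial_1$, with $\phi_0(z_0)=1$. They are supported in
$\gr_q\geq m$ and $\gr_q\leq m$ respectively. So $s^{\F_2}(K)=m$ by
\ref{x:lee}.

Similarly, for $t=0$ the parts of $z$ and $\phi$ in $\gr_\delta=s_0(K)$ are
a cycle and a cocycle for $\dd$ that pair to $1$.
\end{proof}

\section{Linear independence}\label{sec:independence}

We consider tangles with two ends at the top and two at the bottom. Let $I$
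be the identity braid, $\sigma$ the positive generator of the two-strand
braid group, and $E$ the other crossingless tangle, consisting of a cup and
a cap. Write $XY$ for $X$ stacked on $Y$. Write $X+Y$ for $X$ placed to the
left of $Y$, with the adjacent top ends joined and the adjacent bottom ends
joined. The closure $\ol X$ joins the two left ends of $X$ by an arc
carrying the basepoint, and the two right ends by another arc. Put
\[
T=(\sigma^{-2}+\sigma^3)\,\sigma^4,\qquad C=\sigma^{-1}+\sigma^{-1},
\]
and for $k\geq1$ define
\[
L_k=\ol{T^k},\qquad J_k=\ol{T^k\sigma},\qquad K_k=\ol{T^kC}.
\]
Orient $T$, $C$ and $E$ so that both left ends point up and both right ends
point down. Then the three crossings of $\sigma^3$ are positive, and all
other crossings of $T$ and of the clasp $C$ are negative.

The links $L_k$ have two components, while $J_k$ and $K_k$ are knots. The
link $L_1$ is the $(-2,3,4)$ pretzel link, with linking number $-3$. The
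knot $J_1$ is the $(-2,3,5)$ pretzel knot, which is $T_{3,5}$, and all ten
of its crossings are positive. The knot $K_1$ is $10_{132}$, up to
mirroring.

Capping off either end of $T$ gives an unknotted arc, because the $(-2,3)$
pretzel knot is trivial. Hence
\begin{equation}\label{eq:turnback}
TE\cong E\cong ET
\end{equation}
as oriented tangles. Changing one crossing of $C$ turns it into $E$. So
$K_k$ can be unknotted by changing a single negative crossing, and
\begin{equation}\label{eq:range}
-2\leq s_t(K_k)\leq0.
\end{equation}

\begin{theorem}\label{thm:main}
For all $k\geq1$ and $t\geq0$, we have $s_t(K_k)=\max\{-2,-2kt\}$.
\end{theorem}

The upper bound will come from the shape of the Khovanov homology of $K_k$.
The lower bound will come from one cycle for $L_1$, multiplied by itself $k$
times.

\begin{lemma}\label{lem:support}
Over any field, $\rKh(L_k)$ is supported in
\[
\{\gr_h\leq0,\ \gr_\delta=-1\}\cup\{\gr_h\leq-k,\ \gr_\delta\geq1\},
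\]
and $\rKh(K_k)$ is supported in
\[
\{\gr_h\leq0,\ \gr_\delta=-2\}\cup\{\gr_h\leq-k,\ \gr_\delta\geq0\}.
\]
\end{lemma}

\begin{proof}
We use Bar-Natan's complexes of tangles, with delooping and Gaussian
elimination \cite{BN,BNfast}. Write $[i,j]$ for the shift that raises
bidegrees by $(i,j)$. A crossing with resolutions $R_0$ and $R_1$ has
complex $R_0[0,1]\to R_1[1,0]$ if it is positive, and
$R_0[-1,0]\to R_1[0,-1]$ if it is negative. A closed circle contributes
$[0,1]\oplus[0,-1]$. With our orientations, the usual simplification of a
twist region gives
\begin{align*}
\sigma^{-2}&\simeq\big(E[-2,-1]\to E[-1,-1]\to I[0,-2]\big),\\
\sigma^{3}&\simeq\big(I[0,3]\to E[1,2]\to E[2,2]\to E[3,2]\big),\\
C&\simeq\big(E[-2,0]\to I[-1,-1]\to I[0,-1]\big).
\end{align*}
Here the maps between $E$ and $I$ are saddles. The complex of $\sigma^4$
consists of $I[-4,0]$ and copies of $E$.

We keep track of the copies of $I$ only. We have $E+E=E$ and $E+I=I+E=I$,
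while $I+I$ is $I$ together with a circle. So the copies of $I$ in
$\sigma^{-2}+\sigma^3$ have shifts
\[
[-2,2],\quad[-1,2],\quad[0,2],\quad[0,0],\quad[1,0],\quad[2,0],\quad[3,0].
\]
The saddle that splits off the circle has an invertible component
$I[-1,2]\to I[0,0]$. The saddle that absorbs it has an invertible component
$I[0,2]\to I[1,0]$. Cancel these two, and multiply by $\sigma^4$. We find
that $T$ is equivalent to a complex built from copies of $E$ and
\[
I[-6,2],\qquad I[-2,0],\qquad I[-1,0].
\]
Thus $T^k$ is equivalent to a complex in which every $I[i,j]$ has $i\leq-k$
and $j\geq0$. For $T^kC$ the same holds with $i\leq-k$ and $j\geq-1$.

Next, consider the two-strand projector
\[
\Proj=\big(\cdots\to E[-3,1]\to E[-2,1]\to E[-1,1]\to I\big),
\]
the normalized limit of $\sigma^{-N}$, for which $E\Proj$ is contractible
\cite{CK,Roz}. The reduced complex of $\ol I$ has generators in bidegrees
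$(0,1)$ and $(0,-1)$. In $\ol\Proj$, the second of these cancels against
$\ol E[-1,1]$. So the reduced homology of $\ol\Proj$ is supported in
$\{\gr_h\leq0,\ \gr_\delta=1\}$.

Let $X$ be $T^k$ or $T^kC$. There is a short exact sequence of reduced
complexes
\[
0\to\ol X\to\ol{X\Proj}\to\ol{X(\Proj/I)}\to0.
\]
Filter the middle term by the terms of the simplified complex of $X$. The
copies of $E$ contribute nothing, and a copy $I[i,j]$ contributes the
homology of $\ol\Proj[i,j]$. Hence the homology of the middle term lies in
the second set named in the lemma, in each of the two cases.

Filter the last term by the terms of $\Proj/I$. Its homology is a
subquotient of $\bigoplus_{i\geq1}\rKh(\ol{XE})[-i,1]$. By
\eqref{eq:turnback}, $\ol{XE}$ is the unknot if $X=T^k$, with homology in
bidegree $(0,0)$. If $X=T^kC$ it is the negative Hopf link, with homology in
bidegrees $(0,-1)$ and $(-2,-1)$. The connecting homomorphism has bidegree
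$(1,-2)$, so its image lies in the first set named in the lemma. The long
exact sequence completes the proof.\end{proof}

Let $M_k$ be a minimal model for $L_k$. The unknot $\ol{T^kE}$ has a minimal
model with one generator $u$. The saddle from $L_k$ to this unknot gives a
chain map
\[
f_k\colon M_k\to\langle u\rangle,
\]
admissible of degree $-1$. By \ref{x:cob}, its cone
\[
M_k'=M_k\oplus\langle u\rangle,\qquad\text{with $u$ placed in bidegree }
(1,-1),
\]
is a model for $J_k$ up to an overall shift. By Lemma~\ref{lem:support},
$M_k$ is zero in bidegree $(0,1)$. So the model $M'_k$ is also minimal.

\begin{lemma}\label{lem:base}
We have $s_t(L_1)\geq1-2t$.
\end{lemma}

\begin{proof}
The diagrams of $L_1$ and $J_1$ have $(n_+,n_-)=(3,6)$ and $(10,0)$. So the
bidegrees of $J_1=T_{3,5}$ are obtained from those of $M_1'$ by adding
$(6,7)$. By \ref{x:T35}, $M_1'$ has generators
\[
a_{-6},\ a_{-4},\ a_{-3},\ a_{-1}\quad\text{in }\gr_\delta=1,
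\qquad
b_{-2},\ b_0,\ u\quad\text{in }\gr_\delta=-1,
\]
where the subscript is $\gr_h$.

The differential $\dd$ of $M_1'$ maps the span of the first four generators
to the span of the last three. By \ref{x:T35} its homology has rank one, so
its kernel on the first span is one-dimensional. We locate this kernel. By
Corollary~\ref{cor:slice-torus}, $s_0(T_{3,5})=8$. So $T_{3,5}$ has a Lee
cycle $z$ in the span of the $a_i$. It involves $a_{-6}$, since
$H_*(M_1',\partial_1)$ is supported in that homological grading and $z$ is
not a boundary. Moreover $\dd z=0$, because $\dd z$ is the $\gr_\delta=-1$
part of $\partial z$.

It follows that $\dd a_{-1}\neq0$. By minimality $\dd$ raises $\gr_h$ by at
least two, so $\dd a_{-1}=u$. In other words, $f_1(a_{-1})=u$.

Now work in $M_1$. The only generator above $a_{-1}$ is $b_0$, and
minimality excludes an arrow from $a_{-1}$ to $b_0$. So $a_{-1}$ is a
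$\partial$-cycle. It is not a boundary, since $f_1(a_{-1})\neq0$. By
\ref{x:lee}, $H_*(M_1,\partial_1)$ has one generator in $\gr_h=0$, one in
$\gr_h=-6$, and no others. Therefore $a_{-1}=\partial_1c$ for some $c$ in
$\gr_h=-2$. The cycle $a_{-1}+\partial c$ lies in the top grading $\gr_h=0$
and is not a boundary, so it represents $[\gen]$. Hence $a_{-1}$ is a Lee
cycle, and its weight is $1-2t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Place $L_1$ above $L_{k-1}$. An oriented band on the left forms their
connected sum at the basepoints, and an oriented band on the right then
produces $L_k$. By Propositions~\ref{prop:cobordism} and~\ref{prop:sum},
\[
s_t(L_k)\geq s_t(L_1)+s_t(L_{k-1})-1.
\]
Lemma~\ref{lem:base} and induction give
\begin{equation}\label{eq:link}
s_t(L_k)\geq1-2kt.
\end{equation}
The oriented resolution of one crossing of $C$ is isotopic to $I$. So one
more oriented band takes $L_k$ to $K_k$, and $s_t(K_k)\geq-2kt$. Together
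with \eqref{eq:range}, this shows that $s_t(K_k)\geq\max\{-2,-2kt\}$.

For the reverse inequality, combine Proposition~\ref{prop:pl} with
Lemma~\ref{lem:support}. Every linear piece $j+2it$ of $s_t(K_k)$ has
$i\leq0$, so the function is non-increasing. A piece with $j=-2$ takes no
value above $-2$, and every other piece has slope at most $-2k$. Thus the
set of $t$ with $s_t(K_k)>-2$ is an initial interval, on which the slope is
at most $-2k$. Since $s_0(K_k)\leq0$ by \eqref{eq:range}, we have
$s_t(K_k)\leq-2kt$ on that interval.
\end{proof}

We now draw the consequences for the concordance group.

\begin{definition}
For a knot $K$ and $k\geq1$, let $\varphi_k(K)$ be $\frac1{2k}$ times the
right derivative minus the left derivative of $s_t(K)$ at $t=1/k$.
\end{definition}

Each $\varphi_k$ is a concordance homomorphism, and it takes integer values.
Indeed, if two pieces $j+2it$ and $j'+2i't$ meet at $t=1/k$, then the slope
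jumps by $2(i'-i)=k(j-j')$, and $j$ and $j'$ are even for a knot. By
Proposition~\ref{prop:pl}, only finitely many $\varphi_k$ are nonzero on any
given knot. So they define a homomorphism $\varphi$ from the concordance
group to $\Z^\infty=\bigoplus_{k\geq1}\Z$.

\begin{corollary}\label{cor:summand}
There are topologically slice knots $K_1',K_2',\dots$ such that
\[
s_t(K'_k)=\max\{0,\,2-2kt\}\qquad\text{and}\qquad
s^{\F}(K_k')=0\ \text{ for every field }\F.
\]
Moreover:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Each of the families $\{K_k\}$ and $\{K'_k\}$ is a basis for a
$\Z^\infty$ direct summand of the concordance group, and $\varphi$ maps that
summand isomorphically onto $\Z^\infty$.
\item The homomorphism $\varphi$ vanishes on squeezed knots. Hence the
quotient of the concordance group by the subgroup they generate has a
$\Z^\infty$ summand. So does the quotient by the subgroup generated by all
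quasipositive knots and all alternating knots.
\item No nontrivial linear combination of $s_{1/2},s_{1/3},\dots$ agrees, on
topologically slice knots, with a linear combination of the invariants
$s^{\F}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The number $s^{\F}(K)$ is a quantum grading in which $\rKh(K;\F)$ is nonzero
at $\gr_h=0$. So $s^{\F}(K_k)=-2$ for every $\F$, by
Lemma~\ref{lem:support}. Borodzik--Feller \cite{BF} show that every knot is
topologically concordant to a strongly quasipositive knot. Let $Q_k$ be such
a knot for $K_k$. Let $R$ be the untwisted positive Whitehead double of the
right-handed trefoil. It is strongly quasipositive of genus one
\cite{Liv}, and topologically slice because its Alexander polynomial is
trivial \cite{FQ}. In the concordance group, put
\[
K_k'=K_k-Q_k+\big(g(Q_k)+1\big)R.
\]
This class is topologically slice. Every slice-torus invariant takes the
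value $1$ on $K_k'-K_k$, which gives the stated formulas.

By Theorem~\ref{thm:main}, $\varphi_j(K_k)=\varphi_j(K_k')$ is $1$ for $j=k$
and $0$ otherwise. This proves (1). On a squeezed knot $s_t$ does not depend
on $t$, which proves (2). Finally, $s_{1/j}(K_k')$ is nonzero exactly when
$j>k$. So the matrix of these values for $2\leq j\leq N$ and $1\leq k<N$ is
triangular and invertible, which proves (3).
\end{proof}

The same cycles answer a question about the spectral sequence itself. We
index its pages so that $E^2=\rKh$ and $d_r$ raises $\gr_h$ by $r$.

\begin{corollary}\label{cor:pages}
The reduced Szab\'o spectral sequence of the knot $J_k$ has a nonzero
differential $d_r$ with $r>k$.
\end{corollary}

\begin{proof}
By \eqref{eq:link}, $M_k$ has a Lee cycle $z$ supported in
$\gr_\delta\geq1$. By Proposition~\ref{prop:cobordism}, $f_k(z)=u$. Since
$f_k$ is admissible of degree $-1$, only the part $z_1$ of $z$ in
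$\gr_\delta=1$ contributes to $f_k(z)$. Also $\dd z_1=0$ in $M_k$. So
$\dd z_1=u$ in the minimal model $M'_k$ of $J_k$.

The class $u$ is nonzero in $E^2$ and lies in the top homological grading.
Being a boundary, it is hit by some $d_r$, whose source has bidegree
$(1-r,1)$. Lemma~\ref{lem:support} forces $1-r\leq-k$.
\end{proof}

All the corners that we have exhibited occur at $t=1/k$, whereas
Proposition~\ref{prop:pl} allows any positive rational number. We do not
know which others occur. We also do not know whether the resemblance between
$s_0$ and the equivariant Floer invariants of \cite{HLS,IT} comes from an
identity between them.

\begin{thebibliography}{DHST}

\bibitem[Bal]{Bal} J.~A. Baldwin, \emph{On the spectral sequence from
Khovanov homology to Heegaard Floer homology}, Int. Math. Res. Not. (2011);
arXiv:0809.3293.

\bibitem[BN1]{BN} D.~Bar-Natan, \emph{Khovanov's homology for tangles and
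cobordisms}, Geom. Topol. \textbf{9} (2005).

\bibitem[BN2]{BNfast} D.~Bar-Natan, \emph{Fast Khovanov homology
computations}, J. Knot Theory Ramifications \textbf{16} (2007).

\bibitem[BF]{BF} M.~Borodzik and P.~Feller, \emph{Up to topological
concordance, links are strongly quasipositive}, J. Math. Pures Appl.
\textbf{132} (2019).

\bibitem[CK]{CK} B.~Cooper and V.~Krushkal, \emph{Categorification of the
Jones--Wenzl projectors}, Quantum Topol. \textbf{3} (2012).

\bibitem[DHST]{DHST} I.~Dai, J.~Hom, M.~Stoffregen, and L.~Truong,
\emph{More concordance homomorphisms from knot Floer homology}, Geom. Topol.
\textbf{25} (2021).

\bibitem[DLS]{DLS} N.~M. Dunfield, R.~Lipshitz, and D.~Sch\"utz, \emph{Local
equivalence and refinements of Rasmussen's $s$-invariant}, arXiv:2312.09114.

\bibitem[FLL]{FLL} P.~Feller, L.~Lewark, and A.~Lobb, \emph{Squeezed knots},
arXiv:2202.12289.

\bibitem[FQ]{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of
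4-manifolds}, Princeton University Press, 1990.

\bibitem[HLS]{HLS} K.~Hendricks, R.~Lipshitz, and S.~Sarkar, \emph{A
flexible construction of equivariant Floer homology and applications}, J.
Topol. \textbf{9} (2016).

\bibitem[IT]{IT} N.~Iida and M.~Taniguchi, \emph{Monopoles and transverse
knots}, arXiv:2403.15763.

\bibitem[Kho]{Kho} M.~Khovanov, \emph{A categorification of the Jones
polynomial}, Duke Math. J. \textbf{101} (2000).

\bibitem[KWZ]{KWZ} A.~Kotelskiy, L.~Watson, and C.~Zibrowius, \emph{Immersed
curves in Khovanov homology}, arXiv:1910.14584.

\bibitem[KM]{KM} P.~B. Kronheimer and T.~S. Mrowka, \emph{Instantons and
some concordance invariants of knots}, J. Lond. Math. Soc. \textbf{104}
(2021).

\bibitem[Lew]{Lew} L.~Lewark, \emph{Rasmussen's spectral sequences and the
$\mathfrak{sl}_N$-concordance invariants}, Adv. Math. \textbf{260} (2014).

\bibitem[LL]{LL} L.~Lewark and A.~Lobb, \emph{Upsilon-like concordance
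invariants from $\mathfrak{sl}_n$ knot cohomology}, Geom. Topol. \textbf{23}
(2019).

\bibitem[LZ]{LZ} L.~Lewark and C.~Zibrowius, \emph{Rasmussen invariants of
Whitehead doubles and other satellites}, J. Reine Angew. Math. \textbf{816}
(2024).

\bibitem[Lip]{Lip} R.~Lipshitz, \emph{On Khovanov local equivalence groups},
arXiv:2610.37595.

\bibitem[LS]{LS} R.~Lipshitz and S.~Sarkar, \emph{A refinement of
Rasmussen's $s$-invariant}, Duke Math. J. \textbf{163} (2014).

\bibitem[Liv]{Liv} C.~Livingston, \emph{Computations of the
Ozsv\'ath--Szab\'o knot concordance invariant}, Geom. Topol. \textbf{8}
(2004).

\bibitem[OSS]{OSS} P.~Ozsv\'ath, A.~Stipsicz, and Z.~Szab\'o,
\emph{Concordance homomorphisms from knot Floer homology}, Adv. Math.
\textbf{315} (2017).

\bibitem[Par]{Park} J.~Park, \emph{Inequality on $t_\nu$-invariant defined
by Livingston and Naik and its applications}, Proc. Amer. Math. Soc.
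\textbf{145} (2017).

\bibitem[Ras]{Ras} J.~Rasmussen, \emph{Khovanov homology and the slice
genus}, Invent. Math. \textbf{182} (2010).

\bibitem[Roz]{Roz} L.~Rozansky, \emph{An infinite torus braid yields a
categorified Jones--Wenzl projector}, Fund. Math. \textbf{225} (2014).

\bibitem[San]{Sano} T.~Sano, \emph{$y$-ified Khovanov homology, Koszul
duality, and knot concordance}, arXiv:2612.02249.

\bibitem[SSS]{SSS} S.~Sarkar, C.~Seed, and Z.~Szab\'o, \emph{A perturbation
of the geometric spectral sequence in Khovanov homology}, Quantum Topol.
\textbf{8} (2017); arXiv:1410.2877.

\bibitem[See]{Seed} C.~Seed, \emph{Computations of Szab\'o's geometric
spectral sequence in Khovanov homology}, arXiv:1110.0735.

\bibitem[Sza]{Sz} Z.~Szab\'o, \emph{A geometric spectral sequence in
Khovanov homology}, J. Topol. \textbf{8} (2015).

\bibitem[TZ]{TZ} L.~Truong and M.~Zhang, \emph{Annular link invariants from
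the Sarkar--Seed--Szab\'o spectral sequence}, arXiv:1909.05191.

\bibitem[Wat]{Wat} L.~Watson, \emph{Khovanov homology and the symmetry group
of a knot}, Adv. Math. \textbf{313} (2017).

\end{thebibliography}

\end{document}
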